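# Abelian automorphism groups of maximal dynamical rank come from complex tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal compact Kähler space of dimension $n\ge3$ with an action of $\mathbb Z^{n-1}$ in which every non-trivial element has positive entropy. We prove that $X$ has an equivariant bimeromorphic morphism onto the quotient of a complex torus by a finite cyclic group, and that the action comes from the units of a number field. This settles the classification problem of Dinh and Sibony, including the rationally connected case. Rationally connected examples exist exactly in dimensions $3$, $4$ and $5$.

## 1. Introduction

A group of automorphisms of a compact Kähler manifold is *of positive entropy* if all its non-trivial elements have positive topological entropy. For a normal compact Kähler space we measure entropy on an equivariant resolution, in agreement with [Zha16, Zho1]. All spaces are connected.

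Dinh and Sibony [DS] proved that, in dimension $n$, a commutative group $G$ of positive entropy is free abelian of rank at most $n-1$. They raised the problem of classifying the pairs $(X,G)$ with $n\geq 3$ and $G\cong\mathbb Z^{n-1}$; see also [Din, Problem 1.5].

### Previous results

* D.-Q. Zhang [Zha16] treated projective $X$ under any one of three extra hypotheses: $X$ is not rationally connected; or $K_X+D$ is pseudo-effective for a $G$-periodic klt boundary $D$; or $X$ is klt and has no $G$-periodic proper subvariety of positive dimension. Then, for a finite-index subgroup of $G$, $X$ is equivariantly birational to a quotient of an abelian variety. See [Li] for a recent account.
* Dinh, Hu and Zhang [DHZ] reduced the case of solvable groups to that of abelian groups.
* Zhong [Zho1] showed that a $\mathbb Q$-factorial terminal Kähler threefold with such an action is either rationally connected or bimeromorphic to a quasi-étale quotient of a torus. In [Zho2] he gave a second proof, which covers klt threefolds.
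* Cantat and Zeghib [CZ] obtained torus quotients under the stronger hypothesis that a lattice of an almost simple Lie group of rank $n-1$ acts.

The arguments of Zhang and Zhong use the minimal model program and need a pseudo-effective adjoint class. They leave the rationally connected case open, even for smooth projective threefolds.

### New results

**Theorem A.** *Let $X$ be a normal compact Kähler space of dimension $n\ge3$, and let $G\cong\mathbb Z^{n-1}$ be a subgroup of $\operatorname{Aut}(X)$ of positive entropy. Then there are a complex torus $T$, a finite cyclic group $F$ of group automorphisms of $T$ acting freely outside a finite set, and a bimeromorphic morphism*
$$\pi:X\longrightarrow T/F$$
*with the following properties.*

1. *The action of $G$ descends to $T/F$, and each element of $G$ lifts to an affine automorphism of $T$.*
2. *The map $\pi$ is an isomorphism over the complement of a finite set. It contracts every $G$-periodic irreducible proper subvariety to a point.*
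3. *There is a number field $K\subset \operatorname{End}(T)\otimes\mathbb Q$, either totally real of degree $n$ or totally imaginary of degree $2n$, such that $F$ is a group of roots of unity in $K$. The linear parts of the lifts in (1) form a finite-index subgroup of $\mathcal O_K^\times$.*

Conversely, all such data $(T,K,F)$ give examples (Remark 7.1).

**Theorem B.** *In Theorem A, let $\widetilde X$ be an equivariant Kähler resolution of $X$. Exactly one of the following holds.*

* (a) *$T/F$ has canonical singularities, and $\kappa(\widetilde X)=0$.*
* (b) *$n\le5$, $T$ is an abelian variety, and $\widetilde X$ is projective and rationally connected.*

*Case* (b) *occurs for each $n\in\{3,4,5\}$. In particular, $\kappa(\widetilde X)=0$ whenever $n\ge6$.*

**Corollary C.** *Let $X$ be a compact Kähler manifold of dimension $n\ge3$. Let $\Gamma\subset\operatorname{Aut}(X)$ be a group whose elements of zero entropy form a subgroup $N$ with $\Gamma/N\cong\mathbb Z^{n-1}$. Then $X$ has a $\Gamma$-equivariant bimeromorphic morphism onto $T/F$, where $T$ is a torus and $F$ is a finite cyclic group acting freely outside a finite set.*

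Compared with the main theorem of [Zho1], Theorem A holds in every dimension $n\ge 3$, needs no condition on the singularities, and has no rationally connected exception. It answers both questions in the introduction of [Zho1]. It also removes the extra hypotheses from [Zha16]. The analogous statement fails for $n=2$, since there are non-Kummer K3 surfaces with automorphisms of positive entropy.

### Method

We do not use the minimal model program. A growth estimate shows that the nef eigenclasses of $G$ vanish on all periodic subvarieties, so these can be contracted to points (§2). The cotangent sheaf of the contracted space is semistable and contains a periodic stable subsheaf (§4). This subsheaf is unitary flat (§5) and has rank one (§6). It therefore produces a holomorphic $1$-form on a finite cover, and the Albanese map of that cover gives the torus.

### Conventions

Positivity of $(k,k)$-forms and currents means weak positivity, as in [Dem, Ch. III]. We normalize $dd^c$ so that $dd^c\log|z|^2=[z=0]$. In intersection numbers we write forms and divisors for their classes.

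A nef class with positive top self-intersection is big [DP]. If $\alpha_j,\beta_j$ are nef and all $\beta_j-\alpha_j$ are pseudo-effective, then
$$\alpha_1\cdots\alpha_n\le\beta_1\cdots\beta_n.\tag{1.1}$$

In §§2–6, $X$ is a compact Kähler **manifold** of dimension $n\ge3$.

## 2. Contracting the periodic subvarieties

**Definition 2.1.** Let a group $\Gamma$ act holomorphically on $X$. An *eigenframe* consists of nef classes $\xi_1,\dots,\xi_n\in H^{1,1}(X,\mathbb R)$ and characters $\chi_i:\Gamma\to\mathbb R_{>0}$ such that:

* $g^*\xi_i=\chi_i(g)\xi_i$ for all $g\in\Gamma$;
* the class $\xi:=\xi_1+\dots+\xi_n$ satisfies $\xi^n>0$;
* the image of $(\log\chi_1,\dots,\log\chi_n)$ is a lattice of rank $n-1$ in the hyperplane $\{\sum t_i=0\}\subset\mathbb R^n$.

By [DS, Théorèmes 4.3 and 4.7], every group $G\cong\mathbb Z^{n-1}$ of positive entropy has an eigenframe. Eigenframes restrict to finite-index subgroups. They also pull back under equivariant generically finite surjective maps.

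Fix an action with an eigenframe. For a multi-index $\mathbf a$ put $|\mathbf a|=\sum a_i$ and $\chi^{\mathbf a}=\prod\chi_i^{a_i}$. If all $a_i\geq 0$, put $\xi^{\mathbf a}=\prod\xi_i^{a_i}$. For $\mathbf a\in\mathbb Z^n$,
$$\chi^{\mathbf a}=1\iff a_1=\dots=a_n.\tag{2.1}$$
Intersection numbers are $\Gamma$-invariant. Hence $\xi_1\cdots\xi_n$ is the only non-zero monomial of degree $n$, and
$$c\cdot\xi^{n-k}=0\quad\text{for every $\Gamma$-invariant }c\in H^{2k}(X,\mathbb R),\ 0<k<n.\tag{2.2}$$

A subvariety is *periodic* if a finite-index subgroup of $\Gamma$ preserves it.

**Lemma 2.2.** *Let $V\subsetneq X$ be a periodic irreducible subvariety. Let $f:N\to X$ be a holomorphic map from a compact Kähler manifold with $f(N)\subset V$. Then $f^*\xi_i=0$ for all $i$.*

*Proof.* We may assume that $V$ is invariant, that $k=\dim V>0$, and that $i=1$. Let $\omega$ be a Kähler form on $X$ with $\xi-\omega$ pseudo-effective, and put $m=\xi_1\cdot V\cdot\omega^{k-1}\ge0$.

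A smooth real $(n-k+1,n-k+1)$-form representing $\xi_1\cdot V$ is bounded above by $C\omega^{n-k+1}$ for some $C$. Write $g_*=(g^{-1})^*$. By (1.1), for every $g\in\Gamma$,
$$
\begin{aligned}
\chi_1(g)\,m=\xi_1\cdot V\cdot(g_*\omega)^{k-1}
&\le C\,\omega^{n-k+1}\cdot(g_*\omega)^{k-1}\\
&\le C\,\xi^{n-k+1}\cdot(g_*\xi)^{k-1}
= C'\sum_{|I|=n-k+1}\ \prod_{j\in I}\chi_j(g).
\end{aligned}
$$
Here $I$ runs over subsets of $\{1,\dots,n\}$, and $C'$ does not depend on $g$.

Choose $g$ with $\chi_j(g)<1$ for all $j\neq1$. Since $|I|\ge2$, each product on the right is strictly smaller than $\chi_1(g)$. Applying the inequality to the powers of $g$ gives $m=0$.

Let $\nu:\widetilde V\to V$ be a Kähler resolution. The class $\nu^*\omega$ is nef and big. By (1.1), $\nu^*\xi_1\cdot\widetilde\omega^{k-1}=0$ for some Kähler form $\widetilde\omega$. A positive current in the nef class $\nu^*\xi_1$ thus has zero mass, so $\nu^*\xi_1=0$.

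Finally, let $N'$ be a Kähler resolution of a component of $N\times_V\widetilde V$ that dominates $N$. The class $f^*\xi_1$ pulls back to zero on $N'$. Pull-back by a surjective map of compact Kähler manifolds is injective on real cohomology, so $f^*\xi_1=0$. ∎

Let $Z$ be the union of the periodic irreducible proper subvarieties of positive dimension. Let $\operatorname{Null}(\xi)$ be the union of the irreducible subvarieties $V$ of positive dimension with $\xi^{\dim V}\cdot V=0$.

**Proposition 2.3.** *We have $Z=\operatorname{Null}(\xi)$, and this is a proper analytic subset. There is a $\Gamma$-equivariant bimeromorphic morphism $\pi:X\to Y$ onto a normal compact complex space which contracts each connected component of $Z$ to a point and is an isomorphism elsewhere.*

*Proof.* The first assertion is proved as in [Zha16, Lemma 3.9]. By Collins and Tosatti [CT, Theorem 1.1], $\operatorname{Null}(\xi)$ is the non-Kähler locus of $\xi$, a proper analytic subset. The condition $\xi^{\dim V}\cdot V=0$ means that $\xi^{\mathbf a}\cdot V=0$ for all $|\mathbf a|=\dim V$, so it is $\Gamma$-invariant. The components of $\operatorname{Null}(\xi)$ are therefore periodic. The other inclusion follows from (2.2).

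By [Bou, Theorem 3.17], $\xi$ contains a Kähler current with analytic singularities exactly along $Z$. Resolving them gives a composite of smooth blow-ups $\mu_1:X_1\to X$, isomorphic over $X\setminus Z$, and an effective $\mathbb R$-divisor $E_1$ with simple normal crossing support $\mu_1^{-1}(Z)$, such that $\mu_1^*\xi-E_1$ is a Kähler class. The Kähler cone is open, so we may assume that $E_1$ has rational coefficients.

By Lemma 2.2, $\mu_1^*\xi$ vanishes on each component of $E_1$. Hence $-E_1$ restricts to a Kähler class on each component. If $lE_1$ is integral, $\mathcal O(-lE_1)$ is thus ample on each component, and so on the compact complex space $lE_1$.

Grauert's criterion [Gra, §3, Satz 8] says that a compact effective divisor with ample conormal bundle can be contracted. It gives a morphism $X_1\to Y$ onto a normal space which collapses each connected component of $\operatorname{Supp}E_1$ to a point and is an isomorphism elsewhere. This morphism is constant on the fibres of $\mu_1$, so it factors through a morphism $\pi:X\to Y$. The group $\Gamma$ permutes the fibres of $\pi$, and $\pi_*\mathcal O_X=\mathcal O_Y$, so $\Gamma$ acts on $Y$. ∎

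At this stage we know neither that $Y$ is Kähler nor that its singularities are mild.

**Corollary 2.4.**

1. *Every periodic proper analytic subset of $Y$ is finite.*
2. *If $\Sigma\supset\pi(Z)$ is finite, every plurisubharmonic function on $Y\setminus\Sigma$ is constant. So is every holomorphic function.*
3. *Let $f:X\to A$ be an equivariant generically finite surjective morphism to a complex torus. Then the classes $f_*\xi_i$ form an eigenframe on $A$ with Kähler sum, and every periodic proper analytic subset of $A$ is finite.*

*Proof.* Part (1) follows from the definition of $Z$. For (2), plurisubharmonic functions on a normal space extend across analytic subsets of codimension at least two [GR1], and $Y$ is compact.

For (3), the classes $f_*\xi_i$ are pseudo-effective eigenvectors with characters $\chi_i$, and their sum is big. On a torus, pseudo-effective classes are nef and big classes are Kähler. Now apply (2.2). ∎

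## 3. Positive forms on the complement of a finite set

Let $\Sigma\supset\pi(Z)$ be a finite $\Gamma$-invariant subset of $Y$. Put $U=Y\setminus\Sigma$, which we also regard as an open subset of $X$.

A *good compactification* of $U$ is a manifold $M$, obtained from $X_1$ by smooth blow-ups outside $U$, such that $D=M\setminus U=\bigcup D_j$ is a simple normal crossing divisor (possibly empty). Write $\mu:M\to X$ and $p:M\to Y$ for the natural maps. We keep the notation $\xi_i,\xi$ for the pull-backs to $M$.

Each $D_j$ maps into $Z$ or to a point of $X$. So Lemma 2.2 gives
$$\xi_i|_{D_j}=0\quad\text{for all }i,j.\tag{3.1}$$
Adding small multiples of the exceptional divisors to the pull-back of $E_1$, we can write
$$\xi=[\omega]+[E],\tag{3.2}$$
where $\omega$ is a Kähler form on $M$ and $E$ is an effective $\mathbb Q$-divisor with support $D$.

The group $\Gamma$ need not act on $M$. The next lemma makes this harmless. Let $\mathcal H^k$ be the image of $H^{2k}(M,\mathbb R)\to H^{2k}(U,\mathbb R)$.

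**Lemma 3.1.** *Let $k<n$, $c\in\mathcal H^k$ and $|\mathbf a|=n-k$. The number $\langle c,\xi^{\mathbf a}\rangle:=\tilde c\cdot\xi^{\mathbf a}$ does not depend on the lift $\tilde c\in H^{2k}(M,\mathbb R)$ of $c$. The space $\mathcal H^k$ is $\Gamma$-invariant, and*
$$\langle g^*c,\xi^{\mathbf a}\rangle=\chi^{\mathbf a}(g)^{-1}\langle c,\xi^{\mathbf a}\rangle .$$

*Proof.* The kernel of $H^{2k}(M)\to H^{2k}(U)$ is the sum of the images of the Gysin maps $H^{2k-2}(D_j)\to H^{2k}(M)$. This is part of the degeneration of the weight spectral sequence; see [De2, §3.2], and [Fuj] for the Kähler case. By (3.1) and the projection formula, each $\xi_i$ annihilates this kernel. This proves the first assertion.

The class $\mu^*g^*\mu_*\tilde c$ is a lift of $g^*c$. The formula now follows from the projection formula and the invariance of intersection numbers on $X$. ∎

**Lemma 3.2.** *Let $0<k<n$ and $q=n-k$.*

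1. *If $R$ is a closed positive $(k,k)$-current on $M$ with no mass on $D$, then $[R]\cdot\xi^q\ge\int R\wedge\omega^q$.*
2. *If $R$ is a smooth closed positive $(k,k)$-form on $U$, then $[R]\in\mathcal H^k$ and*
$$\int_UR\wedge\omega^q\le\langle[R],\xi^q\rangle<\infty .$$
*In particular, if $R$ is exact on $U$, then $R=0$.*

*Proof.* (1) By (3.1), $\xi\cdot E=0$. Hence $\xi^q=\xi\cdot\omega^{q-1}=\omega^q+E\cdot\omega^{q-1}$. It suffices to show that $[R]\cdot D_j\cdot\omega^{q-1}\ge0$.

Let $s$ be the canonical section of $\mathcal O(D_j)$, and let $\theta$ be the Chern form of a smooth metric on this bundle. For $\varepsilon>0$,
$$\theta+dd^c\log(|s|^2+\varepsilon)\ \ge\ \frac{\varepsilon}{|s|^2+\varepsilon}\,\theta .$$
Wedge with $R\wedge\omega^{q-1}$ and integrate. The left side gives $[R]\cdot D_j\cdot\omega^{q-1}$. The right side tends to $0$ with $\varepsilon$, by dominated convergence.

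(2) We first show that $R$ has finite mass. By (3.1) and (3.2), $-E$ is ample on the fibres of $p$ over $\Sigma$. It is therefore $p$-ample over a neighbourhood $W$ of $\Sigma$. Shrink $W$ so that it has an embedding $z$ into a Euclidean space, and so that finitely many sections $f_\alpha$ generate some $\mathcal O(-lE)\subset\mathcal O_M$ on $p^{-1}(W)$ and embed $p^{-1}(W)$ into $W\times\mathbb P^N$. Put
$$v=|z\circ p|^2+\log\sum|f_\alpha|^2 .$$
Then $v$ tends to $-\infty$ exactly along $D$. The form $dd^cv$ on $p^{-1}(W)\setminus D$ extends to a Kähler form on $p^{-1}(W)$. After shrinking $W$ again, choose a regular value $c\ll0$ such that $\{v\le c\}\cup D$ is compact.

For $m>-c$, let $\kappa_m$ be a smooth convex non-decreasing function which is constant near $-\infty$ and equals the identity on $[-m,\infty)$. Then $\kappa_m\circ v$ is plurisubharmonic, and it is constant near $D$. By Stokes' theorem,
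$$\int_{\{-m<v<c\}}R\wedge dd^cv\wedge\omega^{q-1}\le\int_{\{v<c\}}R\wedge dd^c(\kappa_m\circ v)\wedge\omega^{q-1}=\int_{\{v=c\}}R\wedge d^cv\wedge\omega^{q-1}.$$
The last term does not depend on $m$. So $R$ has finite mass near $D$.

By the Skoda–El Mir theorem [Dem, Ch. III, Theorem 2.3], the extension of $R$ by zero is a closed positive current on $M$. Its class lifts $[R]$, and (1) applies. ∎

## 4. An invariant stable subsheaf

For a coherent sheaf on a manifold, $c_1$ denotes the first Chern class of its determinant. We recall a standard bound. If $\mathcal E$ is a vector bundle on a compact Kähler manifold $(N,\omega_N)$, there is a constant $C$ such that
$$C[\omega_N]-c_1(\mathcal F)\ \text{ is pseudo-effective for every coherent }\mathcal F\subset\mathcal E.\tag{4.1}$$
Indeed, a local generator $\tau$ of $\det\mathcal F$ is a holomorphic section of an exterior power of $\mathcal E$. For a fixed smooth metric on $\mathcal E$ we then have $dd^c\log|\tau|^2\ge-C\omega_N$.

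**Lemma 4.1.** *For every coherent $\mathcal F\subset\Omega^1_X$ and every $|\mathbf a|=n-1$, we have $c_1(\mathcal F)\cdot\xi^{\mathbf a}\le0$.*

*Proof.* Apply (4.1) to the subsheaves $g^*\mathcal F\subset\Omega_X^1$. It shows that the numbers
$$c_1(g^*\mathcal F)\cdot\xi^{\mathbf a}=\chi^{\mathbf a}(g)^{-1}\,c_1(\mathcal F)\cdot\xi^{\mathbf a}$$
are bounded above independently of $g$. By (2.1), $\chi^{\mathbf a}$ takes arbitrarily small values. ∎

For a coherent sheaf $\mathcal F$ on $Y$ put
$$\deg\mathcal F=c_1(\pi^*\mathcal F)\cdot\xi^{n-1}.$$
A prime divisor $P\subset X$ has $P\cdot\xi^{n-1}=0$ if $P\subset Z$, and $P\cdot\xi^{n-1}>0$ otherwise. This has three consequences.

* The degree is additive in exact sequences.
* A torsion sheaf has degree $\ge0$, with equality exactly when its support has codimension at least two.
* The degree can be computed on $X$ or on any good compactification. It does not change if the pull-back of $\mathcal F$ is modified by a homomorphism which is an isomorphism over the complement of a finite subset of $Y$.

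Call a non-zero reflexive sheaf on $Y$ *$0$-semistable* if it has degree $0$ and all its subsheaves have degree $\le0$. Call it *$0$-stable* if, in addition, its non-zero subsheaves of smaller rank have degree $<0$.

Let $\Omega=(\pi_*\Omega^1_X)^{**}$. It has degree $0$ by (2.2). If $\mathcal F\subset\Omega$, then $\deg\mathcal F$ is computed by the image of $\pi^*(\mathcal F\cap\pi_*\Omega_X^1)$ in $\Omega_X^1$. So $\Omega$ is $0$-semistable by Lemma 4.1.

The degree itself is not $\Gamma$-invariant. However, by Lemma 4.1, a subsheaf of $\Omega$ has degree $0$ exactly when all the numbers $c_1\cdot\xi^{\mathbf a}$ vanish. Hence $\Gamma$ permutes the subsheaves of $\Omega$ of degree $0$, and therefore also the $0$-stable ones.

**Lemma 4.2.** *A non-zero homomorphism from a $0$-stable sheaf to a $0$-semistable sheaf is injective with saturated image. Consequently a non-zero homomorphism between $0$-stable sheaves is an isomorphism, and the endomorphisms of a $0$-stable sheaf are scalars.*

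*Proof.* A non-zero kernel would have negative degree, and then the image would have positive degree. So the map is injective. The saturation of the image has degree $\le0$, so it agrees with the image in codimension one. The image is reflexive, so the two are equal. The endomorphisms of a $0$-stable sheaf thus form a finite-dimensional division algebra over $\mathbb C$. ∎

**Proposition 4.3.** *Suppose that $\Gamma=G$ is abelian. Then $\Omega$ has a saturated $0$-stable subsheaf $\mathcal Q$ which is invariant under a finite-index subgroup $G_0\subset G$.*

*Proof.* Among the non-zero saturated subsheaves of degree $0$, one of minimal rank is $0$-stable.

We claim that pairwise non-isomorphic $0$-stable subsheaves $\mathcal Q_1,\dots,\mathcal Q_m$ of $\Omega$ have direct sum. By induction, $\mathcal P=\sum_{j<m}\mathcal Q_j$ is a direct sum. Suppose that $\mathcal P\cap\mathcal Q_m\ne0$. Its degree is $-\deg(\mathcal P+\mathcal Q_m)\ge0$, so it agrees with $\mathcal Q_m$ in codimension one. By reflexivity $\mathcal Q_m\subset\mathcal P$. Some projection $\mathcal Q_m\to\mathcal Q_j$ is then non-zero, hence an isomorphism. This contradiction proves the claim.

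So the $0$-stable subsheaves of $\Omega$ fall into finitely many isomorphism classes. A finite-index subgroup $G_1$ fixes the class of one of them, say $\mathcal Q_1$. By Lemma 4.2, the subsheaves of $\Omega$ isomorphic to $\mathcal Q_1$ are saturated and correspond to the lines in $\operatorname{Hom}(\mathcal Q_1,\Omega)$. The group $G_1$ acts on this projective space by projective transformations. The identity component of the Zariski closure of its image is commutative, so it has a fixed point by Borel's theorem. ∎

## 5. The subsheaf is unitary flat

Let $G\cong\mathbb Z^{n-1}$ be of positive entropy. Take $\mathcal Q$ and $G_0$ from Proposition 4.3, and let $r$ be the rank of $\mathcal Q$.

The locus where $\Omega/\mathcal Q$ is not locally free is finite, by Corollary 2.4(1). Let $\Sigma$ be a finite $G$-invariant set containing this locus and $\pi(Z)$. On $U=Y\setminus\Sigma$, the sheaf $\mathcal Q$ is a $G_0$-invariant subbundle of $\Omega^1_U$.

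Choose a good compactification $p:M\to Y$ on which the $r$-th Fitting ideal of $\mathcal Q$ becomes invertible. Then
$$Q:=p^*\mathcal Q/\text{torsion}$$
is a vector bundle. The Chern classes of $Q|_U$ are $G_0$-invariant. Since $n\ge3$, Lemma 3.1 and (2.1) give
$$c_1(Q)\cdot\xi^{n-1}=0,\qquad \operatorname{ch}_2(Q)\cdot\xi^{n-2}=0.\tag{5.1}$$

**Proposition 5.1.** *The holomorphic bundle $Q|_U$ has a Hermitian metric of zero curvature. This metric is unique up to a positive constant.*

Flatness results of this kind for general nef and big classes appear in [Jin]. In our situation there is a direct proof from the Uhlenbeck–Yau theorem.

*Proof.* Call $\mathcal F\subset Q$ *intermediate* if $0<\operatorname{rank}\mathcal F<r$.

**Step 1. There is $c>0$ with $c_1(\mathcal F)\cdot\xi^{n-1}\le-c$ for all intermediate $\mathcal F$.**

The number $c_1(\mathcal F)\cdot\xi^{n-1}$ is the degree of the inverse image of $p_*\mathcal F$ in $\mathcal Q$. So it is negative. It suffices to show that it takes finitely many values in $[-1,0)$.

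By (4.1), the class $C[\omega]-c_1(\mathcal F)$ contains a closed positive current. Write this current as $R+\sum b_j[D_j]$, where $R$ is closed, positive, and has no mass on $D$. If $c_1(\mathcal F)\cdot\xi^{n-1}\ge-1$, then Lemma 3.2(1) and (3.1) give
$$\int R\wedge\omega^{n-1}\le[R]\cdot\xi^{n-1}\le C\,\omega\cdot\xi^{n-1}+1 .$$
Hence $c_1(\mathcal F)$ lies in a bounded subset of $H^2(M,\mathbb R)/\sum\mathbb R[D_j]$. The image of $H^2(M,\mathbb Z)$ in this quotient is discrete, and intersection with $\xi^{n-1}$ factors through the quotient. This proves the claim.

**Step 2. Approximating metrics.**

For $0<t<1$, the class $\xi-t[E]=(1-t)\xi+t[\omega]$ is Kähler. We construct Kähler forms $\omega_t$ in these classes such that, on each compact subset of $U$, $\omega_t=\omega$ for all small $t$.

Write the current of integration on $E$ as $\theta+dd^c\psi$, with $\theta$ smooth. Then $\psi$ is smooth on $U$ and tends to $-\infty$ along $D$. Choose a smooth function $u_t$ such that $\omega+(1-t)\theta+dd^cu_t$ is Kähler. Put
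$$\omega_t=\omega+(1-t)\theta+dd^c\,\widetilde{\max}\big((1-t)\psi,\ u_t-C_t\big),$$
where $\widetilde\max$ is a regularized maximum. This is a Kähler form on $M$. For a large constant $C_t$, it equals $\omega$ on $\{\psi\ge-1/t\}$.

By Step 1 and (4.1), all intermediate $\mathcal F$ satisfy
$$c_1(\mathcal F)\cdot\omega_t^{n-1}\le-(1-t)^{n-1}c+C't,$$
with $C'$ independent of $\mathcal F$. On the other hand $c_1(Q)\cdot\omega_t^{n-1}\to0$ as $t\to 0$. So $Q$ is slope stable with respect to $\omega_t$ for small $t$.

By [UY], $Q$ has a smooth metric $h_t$ whose curvature $\Theta_t$ satisfies
$$i\Lambda_{\omega_t}\Theta_t=\lambda_t\operatorname{Id},\qquad \lambda_t=\frac{2\pi n\; c_1(Q)\cdot\omega_t^{n-1}}{r\;\omega_t^n}\longrightarrow0 .$$

We claim that $\lambda_t\le0$. Since $p(D_j)$ is a point, $Q|_{D_j}$ is globally generated, so $c_1(Q)|_{D_j}$ is nef. By (5.1),
$$c_1(Q)\cdot\omega_t^{n-1}=c_1(Q)\cdot(\omega_t^{n-1}-\xi^{n-1})=-t\sum_{l=0}^{n-2}c_1(Q)\cdot E\cdot\xi^l\cdot\omega_t^{n-2-l}\le0 .$$

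**Step 3. A non-zero map to a flat bundle.**

Fix a smooth metric $h_0$ on $Q$. Put $w_t=\operatorname{tr}_{h_0}h_t$, and rescale $h_t$ so that $\max_Mw_t=1$. We first show that $w_t$ cannot concentrate along $D$.

Let $W$ be a small neighbourhood of $\Sigma$ in $Y$ such that finitely many sections $\sigma_\alpha$ generate $\mathcal Q$ near $\overline W$. They also generate $Q$ near $p^{-1}(\overline W)$. So on $p^{-1}(\overline W)$ the ratio of $\sum|\sigma_\alpha|^2_{h_t}$ to $w_t$ lies between two positive constants independent of $t$. The Bochner formula gives
$$\Lambda_{\omega_t}\,i\partial\bar\partial|\sigma_\alpha|_{h_t}^2=|\nabla\sigma_\alpha|^2-\lambda_t|\sigma_\alpha|^2\ge0 .$$
Let $M_0=M\setminus p^{-1}(W)$, a compact subset of $U$. By the maximum principle, there is $c_0>0$, independent of $t$, such that
$$\max_{M_0}w_t\ge c_0.\tag{5.2}$$

Next, the Chern–Weil formula reads
$$\int_M\big(|\Theta_t|^2-r\lambda_t^2\big)\frac{\omega_t^n}{n!}=-\frac{8\pi^2}{(n-2)!}\operatorname{ch}_2(Q)\cdot\omega_t^{n-2}.$$
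By (5.1), the $L^2$ norm of $\Theta_t$ tends to $0$.

We use the compactness theorem of Uhlenbeck and Nakajima [Uhl, Nak] in the following form. Consider a sequence of unitary Yang–Mills connections of fixed rank, defined on open sets exhausting a Riemannian manifold, whose curvatures tend to $0$ in $L^2$. Then a subsequence converges in $C^\infty_{\rm loc}$, modulo unitary isomorphisms, to a flat unitary connection.

Hermitian–Einstein connections are Yang–Mills, so the theorem applies on $(U,\omega)$. Along a sequence $t\to0$ we obtain a unitary flat bundle $H$ of rank $r$ on $U$, and isometries $\Phi_t:(Q,h_t)\to H$ over exhausting open sets. They carry the Chern connections to $\nabla_H+A_t$, with $A_t\to0$ in $C^\infty_{\rm loc}$.

As sections of $\operatorname{Hom}((Q,h_0),H)$, these maps satisfy
$$\bar\partial\Phi_t=-A_t^{0,1}\Phi_t,\qquad|\Phi_t|^2=w_t\le1 .$$
By elliptic estimates, a subsequence converges locally uniformly to a holomorphic map $\Phi:Q|_U\to H$. By (5.2), $\Phi\ne0$.

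**Step 4. The map $\Phi$ is an isomorphism.**

Let $\overline H$ be Deligne's canonical extension of $H$ to $M$ [De1]. It has the following description. Where $D=\{z_1\cdots z_l=0\}$, the local monodromy is diagonal in a multivalued parallel orthonormal frame $(e_\alpha)$. The bundle $\overline H$ has the single-valued frame $z^{\mathbf b_\alpha}e_\alpha$, with suitable exponents $\mathbf b_\alpha\in[0,1)^l$.

By the Poincaré–Lelong formula, $c_1(\overline H)$ is a real combination of the $[D_j]$. Hence $c_1(\overline H)\cdot\xi^{n-1}=0$.

Let $\mathcal F\subset\overline H$, and let $\tau$ be a local generator of $\det\mathcal F$. For the flat metric, $\log|\tau|^2$ is plurisubharmonic off $D$ and locally bounded above. So it extends plurisubharmonically across $D$, and $-c_1(\mathcal F)$ is pseudo-effective. It follows that $\mathcal V=(p_*\overline H)^{**}$ is $0$-semistable on $Y$.

By reflexivity, $\Phi$ extends across $\Sigma$ to a map $\mathcal Q\to\mathcal V$. By Lemma 4.2 it is injective with saturated image. The ranks are equal, so it is an isomorphism. Thus $Q|_U$ has a flat metric.

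**Step 5. Uniqueness.**

Let $h,h'$ be flat metrics. The identity map $(Q|_U,h)\to(Q|_U,h')$ is a holomorphic section of a unitary flat bundle. Its squared norm is plurisubharmonic, hence constant by Corollary 2.4(2). By the Bochner formula the identity map is parallel. So $h^{-1}h'$ is a parallel, hence holomorphic, endomorphism of $Q|_U$. It extends to $\mathcal Q$ and is a scalar by Lemma 4.2. ∎

## 6. Construction of the torus

**Proposition 6.1.** *In the setting of §5, $r=1$, and the local parallel sections of $Q|_U\subset\Omega_U^1$ are closed $1$-forms.*

*Proof.* Let $\eta_1,\dots,\eta_r$ be a local parallel orthonormal frame of $Q|_U$. These are holomorphic $1$-forms, and two such frames differ by a constant unitary matrix. So the forms
$$S=i\sum\eta_\alpha\wedge\overline{\eta_\alpha},\qquad B=\sum\eta_\alpha\wedge\overline{d\eta_\alpha}$$
are globally defined on $U$.

The $(2,2)$-form $dB=\sum d\eta_\alpha\wedge\overline{d\eta_\alpha}$ is positive and exact. Since $2<n$, it vanishes by Lemma 3.2(2). Hence all $d\eta_\alpha=0$. Thus $S$ is a closed positive $(1,1)$-form of rank $r$ at every point.

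By the uniqueness in Proposition 5.1, $g^*S=\delta(g)S$ for a character $\delta:G_0\to\mathbb R_{>0}$. By Lemma 3.2(2), $\langle[S],\xi^{\mathbf a}\rangle\ne0$ for some $\mathbf a\in\mathbb Z_{\ge0}^n$ with $|\mathbf a|=n-1$. Lemma 3.1 then gives $\delta=\chi^{-\mathbf a}$.

Suppose that $r\ge2$. Then $S^2$ is a non-zero closed positive $(2,2)$-form. The same argument gives $\delta^2=\chi^{-\mathbf b}$ for some $\mathbf b\in\mathbb Z^n_{\ge0}$ with $|\mathbf b|=n-2$.

By (2.1), the entries of $2\mathbf a-\mathbf b$ are all equal. Their sum is $n$, so they all equal $1$. Hence every $b_i$ is odd, and $|\mathbf b|\ge n$. This is a contradiction. ∎

The use of the Albanese map in the next proposition goes back to [Zha09].

**Proposition 6.2.** *Let $\Gamma$ be any group acting on $X$ with an eigenframe, and suppose that $H^0(X,\Omega_X^1)\ne0$. Then the space $Y$ of Proposition 2.3 is a complex torus.*

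*Proof.* Let $\eta_1,\dots,\eta_q$ be a maximal family of holomorphic $1$-forms on $X$ that are linearly independent at a general point. Let $P$ be the divisorial part of the zero scheme of $\eta_1\wedge\dots\wedge\eta_q$. The saturation of $\bigoplus\mathcal O_X\eta_\alpha$ in $\Omega_X^1$ has first Chern class $[P]$. By Lemma 4.1, $P\cdot\xi^{n-1}\le0$, so $P$ is supported in $Z$.

Any holomorphic $1$-form can be written as $\sum f_\alpha\eta_\alpha$, with $f_\alpha$ holomorphic wherever $\eta_1\wedge\dots\wedge\eta_q\ne0$. By Hartogs' theorem the $f_\alpha$ are holomorphic on $X\setminus Z$. They are constant by Corollary 2.4(2). So the Albanese torus $A$ has dimension $q$, and the Albanese map $\operatorname{alb}:X\to A$ is surjective. It is equivariant for an affine action of $\Gamma$ on $A$.

The class of a general fibre is the pull-back of the class of a point, so it is invariant. If $q<n$, then (2.2) would place all general fibres in $\operatorname{Null}(\xi)=Z$, which is impossible. So $q=n$, and $\operatorname{alb}$ is a local isomorphism outside $Z$.

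By Corollary 2.4(3), $\operatorname{alb}(Z)$ is finite. Hence $\operatorname{alb}$ factors through a finite map $Y\to A$, which is étale over the complement of a finite set. Punctured balls in $A$ are simply connected and $Y$ is normal, so $Y\to A$ is étale. Therefore $Y$ is a torus. ∎

**Theorem 6.3.** *Let $G\cong\mathbb Z^{n-1}$ be of positive entropy. Then $Y=T_0/F_0$, where $T_0$ is a complex torus and $F_0$ is a finite group acting freely outside a finite set. Every element of $G$ lifts to $T_0$.*

*Proof.* Take $U$ and $M$ as in §5. There is an exact sequence
$$0\to H^1(M,\mathbb R)\to H^1(U,\mathbb R)\to\bigoplus_j\mathbb R D_j\to H^2(M,\mathbb R).$$
The last map is injective. Indeed, if $\sum b_jD_j$ has class zero, then $\sum b_j[D_j]=dd^cu$ for an integrable function $u$. This function is pluriharmonic on $U$, hence constant, and so all $b_j=0$. Therefore $b_1(U)=b_1(M)=b_1(X)$.

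If this number is positive, then $Y$ is a torus by Proposition 6.2. So assume it is zero. Then $F_0=H_1(U,\mathbb Z)$ is finite.

Let $U'\to U$ be the maximal abelian cover, with deck group $F_0$. Every element of $G$ lifts to $U'$. Let $\Gamma$ be the group of all lifts. By [GR2], the cover extends uniquely to a normal finite branched cover of $X$, on which $\Gamma$ acts. Let $X'\supset U'$ be its functorial resolution. It is projective over $X$, hence Kähler. The eigenframe of $X$ pulls back to an eigenframe for $(X',\Gamma)$. Let $Z'\subset X'$ and $X'\to Y'$ be given by Proposition 2.3.

The set $X'\setminus U'$ is an invariant proper analytic subset. So it is contained in the union of $Z'$ and a finite set. Conversely $Z'\cap U'=\emptyset$, because $U'\to U$ is finite and $Y$ has no periodic proper subvariety of positive dimension. Thus $U'$ is the complement in $Y'$ of a finite invariant set containing the image of $Z'$, and §3 applies to $U'$.

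The map $X'\to Y$ factors through a finite map $Y'\to Y$. The induced map $Y'/F_0\to Y$ is finite and bimeromorphic, so it is an isomorphism by normality.

By Proposition 6.1, the flat bundle $Q|_U$ has rank one, so its monodromy is trivial on $U'$. A parallel unit section is then a non-zero closed holomorphic $1$-form $\eta$ on $U'$. Apply Lemma 3.2(2) to $i\eta\wedge\bar\eta$ on a good compactification $M'$ of $U'$. It shows that $\eta$ is square integrable on $M'$, so $\eta$ extends holomorphically to $M'$.

Hence $H^0(X',\Omega^1_{X'})\ne0$. By Proposition 6.2, $T_0=Y'$ is a torus. ∎

## 7. Proofs of Theorem A and Corollary C

**The smooth case.** Proposition 2.3 and Theorem 6.3 give an equivariant morphism $\pi:X\to T_0/F_0$ satisfying (1) and (2). The translations in $F_0$ form a subgroup $F_1$, which is normalized by all lifts of elements of $G$. Put $T=T_0/F_1$ and $F=F_0/F_1$. Then $F$ acts freely outside a finite set and contains no non-trivial translation.

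Let $\widetilde G$ be the group of all lifts to $T$ of elements of $G$. It contains $F$. Write $L(g)$ for the linear part of $g\in\widetilde G$.

By Corollary 2.4(3), $(T,\widetilde G)$ has an eigenframe $(\xi_i)$ with Kähler sum $\xi$. We view the $\xi_i$ as semipositive Hermitian forms on the universal cover of $T$. Since $\xi_i^2\cdot\xi^{n-2}=0$, each has rank at most one. Their sum is definite, so there are linear coordinates in which $\xi_j=i\,dz_j\wedge d\bar z_j$. In these coordinates every $L(g)$ is diagonal, and its $j$-th entry has squared modulus $\chi_j(g)$.

Let $K\subset\operatorname{End}(T)\otimes\mathbb Q$ be the commutative algebra of all elements that are diagonal in these coordinates. Let $u\in K\cap\operatorname{End}(T)$ be non-zero. Its kernel is a proper analytic subset invariant under $L(\widetilde G)$. The classes $\xi_i$ are also an eigenframe for the linear action of $L(\widetilde G)$, so this kernel is finite by (2.2). Thus $u$ is an isogeny. It follows that $K$ is a number field.

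The finite group $F$ embeds in $K^\times$, so it is cyclic. If $f\neq1$ is a generator, then $L(f)-1$ is an isogeny, so $f$ has a fixed point. We take this point as the origin. Then $F$ is a group of roots of unity in $K$.

Let $K$ have $r_1$ real and $r_2$ complex places. The group $L(\widetilde G)\subset\mathcal O_K^\times$ has rank at least $n-1$, so Dirichlet's theorem gives $r_1+r_2\ge n$. The degree $r_1+2r_2$ divides $2n$, because $H_1(T,\mathbb Q)$ is a $K$-vector space. There are two cases.

* The degree is $n$. Then $r_2=0$, and $K$ is totally real.
* The degree is $2n$. Then the embedding of $K\otimes\mathbb R$ into the diagonal algebra $\mathbb C^n$ is onto, and $K$ is totally imaginary.

In both cases $\mathcal O_K^\times$ has rank $n-1$. So $L(\widetilde G)$ has finite index in it, which proves (3).

**The singular case.** Let $\rho:\widetilde X\to X$ be the functorial resolution. It is Kähler and $G$-equivariant. The exceptional set of $\rho$ is an invariant proper analytic subset, so every positive-dimensional fibre of $\rho$ lies in the set $Z$ of $\widetilde X$. The fibres are connected. Hence $\widetilde X\to T/F$ is constant on them and factors through the normal space $X$. Properties (1)–(3) follow from those for $\widetilde X$. This proves Theorem A. ∎

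**Remark 7.1.** Conversely, let $T$ be an $n$-dimensional torus and let $K\subset\operatorname{End}(T)\otimes\mathbb Q$ be a field of one of the two types. Put $\mathcal O=K\cap\operatorname{End}(T)$, and let $F\subset\mathcal O^\times$ be a finite subgroup. Then $F$ acts freely outside a finite set. Any torsion-free finite-index subgroup of $\mathcal O^\times$ is isomorphic to $\mathbb Z^{n-1}$ and acts on $T/F$. It is of positive entropy, because a unit of infinite order has a conjugate of modulus greater than one.

*Proof of Corollary C.* By [DHZ, Theorem 1.2], either $X$ is a torus, or $N$ is finite and $\Gamma$ is virtually $\mathbb Z^{n-1}$. In the first case there is nothing to prove. In the second, choose a normal finite-index subgroup $G\cong\mathbb Z^{n-1}$. It meets $N$ trivially, so Theorem A applies to it. The set $Z$ of $G$ is $\Gamma$-invariant, so the contraction $\pi$ is $\Gamma$-equivariant. ∎

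## 8. Proof of Theorem B

We may assume that $X$ is smooth. Let $f\in F$ have order $m\ge2$ and eigenvalues $e^{2\pi ib_j/m}$, with $0<b_j<m$. Its *age* is $\sum_jb_j/m$.

The group $F$ fixes the origin and contains no quasi-reflection. By the Reid–Tai criterion [Rei, §4], $T/F$ has canonical singularities if and only if every $f\ne1$ has age at least $1$. The link between ages and uniruledness of torus quotients is due to Kollár and Larsen [KL].

**Lemma 8.1.** *Every $f\in F\setminus\{1\}$ has age at least $n/6$.*

*Proof.* For $m\in\{2,3,4,6\}$ this is clear. Otherwise Euler's function satisfies $\varphi(m)\ge4$.

Let $\|x\|$ be the distance from $x$ to $\mathbb Z$, and put $s(m)=\sum_{b\in(\mathbb Z/m)^\times}\|b/m\|$. The space $H_1(T,\mathbb Q)$ is a vector space over the cyclotomic field $\mathbb Q(f)$. So each primitive $m$-th root of unity occurs $2n/\varphi(m)$ times among the eigenvalues of $f$ and their conjugates. Hence
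$$\operatorname{age}(f)\ge\sum_j\|b_j/m\|=\frac{n\,s(m)}{\varphi(m)}.$$

The sum $\sum_{b\bmod d}\|b/d\|$ equals $d/4$ for even $d$, and $(d-1/d)/4$ for odd $d$. Möbius inversion, with Möbius function $\mu$, gives
$$4s(m)=\varphi(m)-\sum_{d\mid m,\ d\text{ odd}}\frac{\mu(m/d)}{d}.$$
The last sum vanishes if $4\mid m$. Otherwise its absolute value is $\frac1{m'}\prod_{\ell\mid m'}(\ell-1)\le1$, where $m'$ is the odd part of $m$ and $\ell$ runs over primes. Therefore $s(m)\ge(\varphi(m)-1)/4\ge\varphi(m)/6$. ∎

The canonical class of $T/F$ is torsion. So if $T/F$ has canonical singularities, then $\kappa(X)=0$ and we are in case (a).

Suppose that $T/F$ is not canonical. Then some $f\neq 1$ has age less than $1$, and Lemma 8.1 gives $n\le5$.

For this $f$ we have $0<(b_j+b_k)/m<1$ whenever $j\neq k$. So $T$ has no non-zero $F$-invariant holomorphic $2$-form. A holomorphic $2$-form on $X$ gives an $F$-invariant one on the complement of a finite subset of $T$, and it extends to $T$. Hence $H^{2,0}(X)=0$, and $X$ is projective by Kodaira's theorem. The torus $T$ is then Moishezon, so it is an abelian variety.

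Write $K_X\sim_{\mathbb Q}\sum a_jP_j$, where the $P_j$ are the $\pi$-exceptional prime divisors and the $a_j$ are their discrepancies. Some $a_j$ is negative. A closed positive current in $c_1(K_X)$ would have the form $\sum a_j[P_j]+dd^cu$, with $u$ plurisubharmonic on $X\setminus Z$. By Corollary 2.4(2), $u$ would be constant, which contradicts positivity. So $K_X$ is not pseudo-effective, and $X$ is uniruled by [BDPP].

Let $V$ be a very general fibre of the maximal rationally connected fibration of $X$ [Kol, IV.5]. It has positive dimension. This fibration is almost holomorphic and is preserved by $G$, so the class of $V$ is $G$-invariant. If $V\neq X$, then (2.2) gives $V\subset\operatorname{Null}(\xi)=Z$, which is impossible for a very general fibre. So $X$ is rationally connected, and we are in case (b). The two cases exclude each other.

Finally, let $\zeta=e^{2\pi i/6}$, let $T=(\mathbb C/\mathbb Z[\zeta])^n$, and let $F=\langle\zeta\rangle$ act by scalars. As in [DS, Exemple 4.5], the units of a totally real field of degree $n$ give a subgroup $\mathbb Z^{n-1}\subset\operatorname{GL}_n(\mathbb Z)$ of positive entropy. It commutes with $F$, so it acts on $T/F$. The element $\zeta$ has age $n/6$. Hence case (b) occurs for $n=3,4,5$. ∎
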